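\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Otil}{\tilde{O}}
\newcommand{\Ohat}{\widehat{O}}
\newcommand{\Main}{\textsc{Main}}
\newcommand{\Report}{\textsc{Report}}
\newcommand{\Repair}{\textsc{Repair}}
\renewcommand{\paragraph}[1]{\medskip\noindent\textbf{#1}}

\title{Maximal $k$-Edge-Connected Subgraphs in Almost-Linear Time\\ for Every $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the \emph{maximal $k$-edge-connected subgraphs} of an undirected graph with $m$ edges can be computed in $m^{1+o(1)}$ expected time for every $k$, even when the edges have polynomially bounded integer weights. Almost-linear time was known only for unweighted graphs and small $k$: for $k=\log^{o(1)}n$ [Saranurak and Yuan 2023], and for $k\le 2^{\log^{3/4-\Omega(1)}n}$ through dynamic minimum cut [El-Hayek, Henzinger, and Li SODA'26]. For general $k$, the best bound was $\Otil(m\cdot\min\{m^{3/4},n^{4/5}\})$ [Nalam and Saranurak 2023].

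We can also maintain these subgraphs under edge deletions in $m^{1+o(1)}$ total time, and compute the exact strength of every edge in $m^{1+o(1)}$ time. The main idea is to cover all near-minimum cuts by growing regions of near-linear total volume, and to watch each region with an exact decremental flow algorithm.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an undirected graph with $n$ vertices, $m$ edges, and positive integer edge weights. It is \emph{$k$-edge-connected} if every set of edges whose removal disconnects it has weight at least $k$. The inclusion-maximal vertex sets that induce $k$-edge-connected graphs form a partition of $V$, called the \emph{maximal $k$-edge-connected subgraphs} of $G$. This paper is about the time needed to find this partition.

The folklore algorithm deletes cuts of value less than $k$ until none is left, and takes $\Otil(mn)$ time. Most progress has been on unweighted graphs with small $k$. The case $k\le2$ takes linear time \cite{Tar72}. Local cut algorithms gave the bounds $\Otil(m\sqrt n\,k^{O(k)})$ \cite{CHILP17} and $\Otil(mk+n^{3/2}k^3)$ \cite{FNSYY20}, and Georgiadis et al.~\cite{GIKP22} obtained $\Otil(m+n^{3/2}k^8)$ deterministically. Saranurak and Yuan \cite{SY23} were the first to reach almost-linear time, with a deterministic $O(m+n^{1+o(1)})$ bound for $k=\log^{o(1)}n$. Running the folklore algorithm on the recent dynamic minimum cut structure of El-Hayek, Henzinger, and Li \cite{EHL26} extends the almost-linear range to $k\le2^{\log^{3/4-c}n}$ for any constant $c>0$. For arbitrary $k$ and for weighted graphs, the best bound we are aware of is $\Otil(m\cdot\min\{m^{3/4},n^{4/5}\})$, due to Nalam and Saranurak \cite{NS23}.

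The situation is different for the \emph{$k$-edge-connected components}, which group two vertices together when their minimum cut in the whole graph is at least $k$. These can be read off a Gomory-Hu tree, and so take $m^{1+o(1)}$ time for every $k$ \cite{AKL25}. Deleting the edges between components can create new small cuts, however, and this can repeat $\Omega(n)$ times. Saranurak and Yuan asked whether the two problems can nevertheless both be solved in almost-linear time.

\paragraph{Our results.}
We show that they can. Throughout the paper, weights are positive integers bounded by a polynomial in the size of the graph.

\begin{theorem}\label{thm:main}
There is a Las Vegas algorithm that, given a weighted undirected graph $G$ with $m$ edges and any integer $k$, computes the maximal $k$-edge-connected subgraphs of $G$ in $m^{1+o(1)}$ expected time. If $G$ is unweighted, the expected time can also be bounded by $O(m+(nk)^{1+o(1)})$.
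\end{theorem}

In particular, the $O(m+n^{1+o(1)})$ bound of \cite{SY23} holds for all $k=n^{o(1)}$. Their decremental result also extends to all $k$ and to weighted graphs.

\begin{theorem}\label{thm:dyn}
There is a randomized algorithm that, given a weighted undirected graph $G$ with $m$ edges and any integer $k$, maintains the maximal $k$-edge-connected subgraphs of $G$ under edge deletions. With high probability it is correct at all times and takes $m^{1+o(1)}$ total time, even if the deletions depend on its earlier outputs.
\end{theorem}

The \emph{strength} of an edge \cite{BK15} is the largest $k$ such that the edge lies in a $k$-edge-connected subgraph. Nalam and Saranurak compute $(1+\epsilon)$-approximate strengths within their time bound above. We get the exact values.\footnote{Chandrasekaran and Sagar \cite{CS26} recently computed the canonical cut hierarchy in almost-linear time. That hierarchy is defined by a different notion, also called strength, which is tied to tree packing.}

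\begin{corollary}\label{cor:strength}
The strengths of all edges of a weighted undirected graph can be computed exactly in $m^{1+o(1)}$ expected time.
\end{corollary}

Unlike the algorithms of \cite{SY23,EHL26} for small $k$, ours are randomized. We leave open a deterministic algorithm for all $k$, as well as an $\Otil(m)$ bound.

\paragraph{Previous Approaches and Our Techniques.}
The algorithms of \cite{GIKP22,SY23} run on top of an exact dynamic connectivity structure \cite{Tho07,JS21}, and no such structure with subpolynomial update time is known for large $k$. Sampling reduces $k$ to $O(\log n)$, but a sample cannot tell a cut of value $k-1$ from one of value $k$. We therefore use the sample only to decide \emph{where} to look, and make each decision exactly.

First, we arrange that small cuts are only sought when every connected component is nearly $k$-edge-connected. For this we use a geometric sequence of thresholds, as in \cite{EHL26}. Next, we rank the vertices randomly, in the spirit of isolating cuts \cite{LP20}, and assign every near-minimum cut to its first vertex $v$. Each vertex $v$ grows a \emph{region} by absorbing near-minimum cuts assigned to it. As in \cite{CHILP17,SY23}, new cuts are sought only from endpoints of deleted edges. The key fact is that the regions have total volume $\Otil(m)$ over the entire deletion sequence. Whether the region of $v$ contains a set of value less than $k$ that includes $v$ is a threshold flow question, which the decremental algorithm of van den Brand et al.~\cite{BCK24} answers exactly. That algorithm needs its graph in advance, so we simulate the growth of a region by deleting edges from a fixed switching network.

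To grow the regions, we need approximate minimum cuts between small vertex sets in the sample. For this we adapt the cluster hierarchy that El-Hayek, Henzinger, and Li \cite{EHL25,EHL26} built for global minimum cut. It uses the boundary-sparse cuts of \cite{HLRW24} and the local contraction of \cite{NS23}. The design of that data structure is theirs; we prove the version with terminals in full.

\paragraph{Organization.}
Section~\ref{sec:prelim} lists the tools we use. Sections~\ref{sec:static} and~\ref{sec:dynamic} derive Theorems~\ref{thm:main} and~\ref{thm:dyn} from a data structure that we call a monitor. Section~\ref{sec:monitor} builds the monitor, and Section~\ref{sec:oracle} builds the cut oracle that it needs. Corollary~\ref{cor:strength} is proved in Appendix~\ref{sec:strength}.

\section{Preliminaries}\label{sec:prelim}

Graphs may have parallel edges. The input has no loops or isolated vertices, so $n\le2m$. The \emph{value} $d_G(X)$ of a vertex set $X$ is the total weight of the edges leaving it. A \emph{cut} is a nonempty proper subset of the vertex set of one connected component. We call $G$ \emph{piecewise $\kappa$-connected} if every cut has value at least $\kappa$. We write $D_\theta(G)$ for the set of edges that leave some cut of value less than $\theta$; these are the edges between different $\theta$-edge-connected components. The volume $\vol(X)$ is the sum of the unweighted degrees of the vertices of $X$ in the \emph{initial} input graph, so it does not change under deletions.

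Fix an arbitrarily small constant $\eta>0$ and assume that $m$ is large. We write $\Ohat(x)$ for $x\cdot m^{O(\eta)}$, where the constant in the exponent is absolute. We prove time bounds of $\Ohat(m)$; letting $\eta$ tend to zero slowly enough gives $m^{1+o(1)}$. ``With high probability'' (w.h.p.) means with probability $1-m^{-a}$ for any desired constant $a$, and $C$ denotes a sufficiently large constant.

\begin{theorem}[Decremental threshold flow \cite{BCK24}]\label{thm:flow}
Consider a graph with $M$ edges and integer capacities bounded by $M^{O(1)}$, two vertices $s,t$, and an integer $\theta$. There is a deterministic algorithm that handles $Q$ edge deletions and capacity decreases in $(M+Q)M^{o(1)}$ total time, and reports after each whether the minimum $s$-$t$ cut is less than $\theta$.
\end{theorem}

\begin{theorem}[Gomory-Hu trees \cite{AKL25}]\label{thm:gh}
For a graph $G$ with $M$ edges and integer weights bounded by $M^{O(1)}$, a Gomory-Hu tree, and hence $D_\theta(G)$, can be computed deterministically in $M^{1+o(1)}$ time.
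\end{theorem}

When we apply these theorems to a small graph, we pad it with dummy edges to size $m^{\eta}$, so that its weights are polynomial in its size. The cost is then $\Ohat(1)$ per edge and update.

An unweighted graph is a \emph{$\phi$-expander} if in every bipartition, the number of crossing edges is at least $\phi$ times the smaller of the degree sums of the two sides.

\begin{theorem}[Decremental expander decomposition {\cite[main theorem, deterministic version]{HKPW23}}]\label{thm:expander}
Given $\phi\in(0,1)$ and an unweighted multigraph with at most $M$ edges undergoing edge deletions, one can maintain a partition of the vertices into clusters in $M^{1+o(1)}/\phi^2$ total time. The partition only gets finer, each cluster induces a $\phi/M^{o(1)}$-expander, and at most $\phi M^{1+o(1)}$ edges ever join different clusters.
\end{theorem}

\begin{theorem}[Counting and sampling cuts \cite{KS96,Kar99}]\label{thm:karger}
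Let $G$ be $\kappa$-edge-connected with at most $2m$ vertices. For constant $\alpha$, it has $m^{O(1)}$ cuts of value at most $\alpha\kappa$. If $p\kappa\ge C\log m$ and each weight $w(e)$ is independently replaced by $pw(e)$ rounded randomly and without bias to an adjacent integer, then w.h.p.\ every cut $X$ gets a value in $(1\pm0.01)\,p\,d_G(X)$.
\end{theorem}

\begin{theorem}[Sparse certificates \cite{GIKP22}]\label{thm:cert}
In $O(m)$ time, one can find a spanning subgraph of an unweighted graph that has $O(kn\log n)$ edges and the same maximal $k$-edge-connected subgraphs.
\end{theorem}

We also use fully dynamic connectivity \cite{HLT01}, which takes polylogarithmic amortized time per operation. With the usual augmentation of its Euler tour trees, it gives the minimum key in a component, and counts or lists the items stored in a component.

\section{The Static Algorithm}\label{sec:static}

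We reduce Theorem~\ref{thm:main} to the following data structure, which we construct in Section~\ref{sec:monitor}.

\begin{lemma}[Monitor]\label{lem:monitor}
Let $\kappa<\theta\le1.01\kappa+1$ be positive integers. There is a randomized data structure for a graph $G$ undergoing edge deletions, with an operation $\Report$ that always returns a subset of $D_\theta(G)$. Fix in advance a sequence of deletions and at most $m+1$ calls to $\Report$ such that, at each call,
\begin{enumerate}
\item $G$ is piecewise $\kappa$-connected, and
\item the edges of $D_\theta(G)$ are deleted before the next call.
\end{enumerate}
Then w.h.p.\ every call returns exactly $D_\theta(G)$, and the total time is $\Ohat(m)$.
\end{lemma}

We may assume that $k$ is at most the total weight plus one. Let $k_0=1$ and $k_j=\min\{k,\lfloor1.01k_{j-1}\rfloor+1\}$, and let $h=O(\log m)$ be the first index with $k_h=k$. For $j=1,\dots,h$, let $\mathcal M_j$ be a monitor with $\kappa=k_{j-1}$ and $\theta=k_j$. All monitors see the same working graph $G'$, which initially equals $G$.

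\begin{algorithm}[H]
\caption{$\Main$}\label{alg:main}
\DontPrintSemicolon
$j\gets1$.\;
\While{$j\le h$}{
 $D\gets\mathcal M_j.\Report()$.\;
 \leIf{$D=\emptyset$}{$j\gets j+1$}{delete $D$ from $G'$ in sorted order and set $j\gets1$.}
}
\Return the connected components of $G'$.\;
\end{algorithm}

\paragraph{Correctness.}
A deleted edge leaves a cut of value less than $k$ in $G'$, so it lies in no $k$-edge-connected subgraph of $G'$. Hence the following invariant holds whatever the random choices are:
\begin{equation}\label{eq:inv}
\text{every $k$-edge-connected subgraph of $G$ is a subgraph of $G'$.}
\end{equation}
So the output is correct whenever $G'$ ends up piecewise $k$-connected.

Consider the \emph{ideal run}, in which every call to $\mathcal M_j$ returns exactly $D_{k_j}(G')$. This run is determined by the input. In it, $\mathcal M_j$ is called only when $G'$ is piecewise $k_{j-1}$-connected: this is trivial for $j=1$, and otherwise $\mathcal M_{j-1}$ has just returned the empty set. Every return to $j=1$ follows a deletion, so each monitor is called at most $m+1$ times. Thus Lemma~\ref{lem:monitor} applies to the sequence that each monitor receives in the ideal run. The real run agrees with the ideal run up to the first wrong answer, so w.h.p.\ the two coincide. The ideal run ends with a piecewise $k$-connected graph.

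\paragraph{Running Time.}
The $h$ monitors take $\Ohat(m)$ time w.h.p. We abort if this bound is exceeded, and otherwise check with Theorem~\ref{thm:gh} that $D_k(G')=\emptyset$. If either test fails, we start over. By \eqref{eq:inv}, the result is a Las Vegas algorithm with expected time $\Ohat(m)$. For an unweighted graph we may first apply Theorem~\ref{thm:cert}. This proves Theorem~\ref{thm:main}.

\section{The Decremental Algorithm}\label{sec:dynamic}

We run $\Main$ once and keep the monitors. When an edge is deleted from $G$, we do nothing if it is already absent from $G'$. Otherwise we delete it from $G'$ and run $\Main$ again.

\paragraph{Correctness.}
Deleting an edge from both graphs preserves \eqref{eq:inv}. Fix the random choices of the adversary. The ideal run is then again a fixed sequence, because the adversary sees only the partitions, which in that run do not depend on our random choices. Each return to $j=1$ still follows a deletion from $G'$, so the argument of Section~\ref{sec:static} applies unchanged.

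\paragraph{Running Time.}
The monitors take $\Ohat(m)$ time in total. We store a component label at each vertex and relabel the smaller side whenever a component of $G'$ splits, which takes $\Otil(m)$ total time. This proves Theorem~\ref{thm:dyn}.

\section{The Monitor}\label{sec:monitor}

In this section we prove Lemma~\ref{lem:monitor}. Call a cut \emph{deficient} if its value in $G$ is less than $\theta$. We cap all weights at $\theta$. This changes neither the deficient cuts nor the first assumption of the lemma.

\subsection{Small Cuts and Their Leaders}

Let $p=\min\{1,C\log m/\kappa\}$ and $\lambda=\lceil0.99p\kappa\rceil=O(\log m)$. At the start, we build an unweighted multigraph $H$ with $pw(e)$ copies of each edge $e$, rounded randomly. An edge has $O(\log m)$ copies, and they are deleted together with it. By Theorem~\ref{thm:karger} and a union bound, w.h.p.\ the following holds at every call: $H$ has the same components as $G$, it is piecewise $\lambda$-connected, and every deficient cut $X$ satisfies
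\[ d_H(X)\le1.01\,p\,(\theta-1)\le1.01^2p\kappa\le1.1\lambda. \]
We condition on this event. All statements below concern the graphs at the time of a call.

A cut $X$ is \emph{small} if $d_H(X)\le1.2\lambda$. Then $H[X]$ is connected, since each of its components contributes at least $\lambda$ to $d_H(X)$. The next lemma rests on a three-set inequality that is standard in the study of near-minimum cuts (see, e.g., \cite{Ben95}).

\begin{lemma}\label{lem:two}
If the members of a family of small cuts have a common vertex, then the union of the family is the union of at most two members.
\end{lemma}
\begin{proof}
Take a minimal subfamily with the same union, and suppose it has three members $X_1,X_2,X_3$. Let $Y_0=X_1\cap X_2\cap X_3$, and let $Y_i$ consist of the vertices of $X_i$ that are in neither of the other two sets. All four are nonempty, so they are cuts. Label each vertex by its membership vector in $\{0,1\}^3$; the sets $Y_i$ correspond to the four vectors of odd weight. An edge contributes the Hamming distance between the labels of its ends to $\sum_i d_H(X_i)$. It contributes no more to $\sum_i d_H(Y_i)$, because distinct odd vectors are at distance $2$. Hence $4\lambda\le\sum_i d_H(Y_i)\le\sum_i d_H(X_i)\le3.6\lambda$, a contradiction.
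\end{proof}

Choose a uniformly random order of the $2m$ half-edges of the initial graph $G$. The \emph{rank} $\rho(v)$ is the position of the first half-edge at $v$. The \emph{leader} of a vertex set is its vertex of smallest rank. Put $\nu(v)=Cm\log m/\rho(v)$. Ranks are distinct, so $\sum_v\nu(v)=O(m\log^2m)$.

\begin{lemma}\label{lem:rank}
W.h.p., at every call:
\begin{enumerate}
\item[(a)] every small cut with leader $v$ has volume at most $\nu(v)$;
\item[(b)] for each vertex $x$, the small cuts containing $x$ have $O(\log^2m)$ distinct leaders.
\end{enumerate}
\end{lemma}
\begin{proof}
There are $m^{O(1)}$ small cuts over all calls, and they do not depend on the ranks. A fixed set $X$ misses the first $t$ half-edges with probability at most $e^{-t\,\vol(X)/2m}$, so a union bound gives (a).

Let $t$ be a power of two. By a Chernoff bound, w.h.p.\ every small cut of volume at most $Cm\log m/t$ has $O(\log m)$ vertices of rank less than $2t$. By (a), this covers every small cut whose leader has rank in $[t,2t)$. Among these cuts, those containing $x$ are covered by two of them, by Lemma~\ref{lem:two}. So they have $O(\log m)$ leaders. Summing over $t$ gives (b).
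\end{proof}

\subsection{Regions}

Let $K(v)$ be the current component of $v$. We call $v$ \emph{active} if it is not the leader of $K(v)$. An inactive vertex stays inactive. Each vertex $v$ has a \emph{region} $U_v$, which is initially empty and changes only by the following rule:
\begin{quote}
during a call at which $v$ is active, we may add to $U_v$ a small cut whose leader is $v$.
\end{quote}
In particular, no vertex of $U_v$ has smaller rank than $v$. Write $U_v^\circ=U_v\cap K(v)$.

\begin{lemma}\label{lem:volume}
At every call, each active $v$ has $\vol(U_v^\circ)\le2\nu(v)$ and $d_H(U_v^\circ)\le2.4\lambda$. Moreover, at the end, $\sum_v\vol(U_v)=O(m\log^3m)$.
\end{lemma}
\begin{proof}
Let $Y$ be a cut that was added to $U_v$. The set $Y\cap K(v)$ contains $v$, misses the leader of $K(v)$, and has no larger value in $H$ than $Y$ had. So $U_v^\circ$ is a union of currently small cuts with leader $v$. The first claim follows from Lemmas~\ref{lem:two} and~\ref{lem:rank}(a). By Lemma~\ref{lem:rank}(b), each vertex lies in $U_v^\circ$ for $O(\log^2m)$ active vertices $v$.

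For a pair $(x,v)$ with $x\in U_v$, consider the last call at the end of which $v$ is active and $x\in U_v^\circ$. The pairs for which this is the last call with $v$ active contribute at most $2\nu(v)$ for each $v$. For any other pair, $x$ and $v$ are in different components at the next call. So the volume of $K(x)$ or of $K(v)$ has dropped by at least half between the two calls. A vertex $x$ sees its component halve $O(\log m)$ times, and each time it accounts for $O(\log^2m)$ pairs $(x,v)$, each of volume $\vol(\{x\})$. A vertex $v$ sees its component halve $O(\log m)$ times, and each time it accounts for volume at most $2\nu(v)$. The total is $O(m\log^3m)$.
\end{proof}

We find small cuts with the following oracle, which is constructed in Section~\ref{sec:oracle}.

\begin{lemma}[Cut oracle]\label{lem:oracle}
Let $\lambda=O(\log m)$ be a positive integer, and let $H$ be an unweighted multigraph with $\Otil(m)$ edges undergoing deletions. A query is asked only when $H$ is piecewise $\lambda$-connected, and consists of two disjoint nonempty sets $A,B$ of $\Otil(1)$ vertices, all in one component. There is a data structure that answers a query either by failing or by returning at most $1.2\lambda$ edges that separate $A$ from $B$. W.h.p., it does not fail if $1.1\lambda$ edges suffice. Queries may be adaptive, and $\Otil(m)$ of them take $\Ohat(m)$ total time, including all updates.
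\end{lemma}

Removing the returned edges $F$ leaves exactly two pieces of the component, since three pieces would force $|F|\ge1.5\lambda$. One piece $Y$ contains $A$ and avoids $B$, and it is a small cut. We say that the oracle \emph{returns $Y$}. By temporarily deleting $F$ from a dynamic connectivity structure for $H$, we can find the leader of $Y$ and test membership in $Y$ in $\Otil(1)$ amortized time.

\subsection{Testing a Growing Region}

Each nonempty region gets an exact tester. The switching network in the proof is a variant of Cantor's nonblocking network \cite{Can71}.

\begin{lemma}\label{lem:tester}
Let $G$ undergo edge deletions, and let $U$ be a growing vertex set whose first element is $v$. There is a data structure that \emph{fires} as soon as some set $X$ with $v\in X\subseteq U$ has $d_G(X)<\theta$, and not before. It needs to be told only about deletions incident to $U$. W.h.p.\ its total time is $\Ohat(\vol(U))$, for the final set $U$.
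\end{lemma}
\begin{proof}
Rebuilding whenever $\vol(U)$ doubles, we may assume that we know a bound $M=2^g\ge\vol(U)$. We apply Theorem~\ref{thm:flow} to the following graph with $\Otil(M)$ edges, all of initial capacity $\theta$.
\begin{itemize}
\item There is a path $a_1,\dots,a_M$, and each $a_i$ is joined to a \emph{port} $b_i$. We identify the indices $i$ with the strings in $\{0,1\}^g$.
\item There are $4(g+1)$ copies of the butterfly. Copy $c$ has nodes $(c,\ell,\sigma)$ for $0\le\ell\le g$ and $\sigma\in\{0,1\}^g$. For $\ell\ge1$, the node $(c,\ell-1,\sigma)$ is joined to the two nodes $(c,\ell,\sigma')$ for which $\sigma'$ agrees with $\sigma$ outside bit $\ell$. Port $b_i$ is joined to $(c,0,i)$ for every $c$.
\item Every node above is \emph{tied} to the sink $t$ by an edge. The source is $a_1$.
\end{itemize}

When $x$ joins $U$, we give it the next $\vol(\{x\})$ indices, one for each edge initially incident to $x$. We delete the ties of this block of nodes $a_i$ and the path edge following the block. If index $i$ stands for edge $e$, we lower the capacity of $a_ib_i$ to $w(e)$, and we delete $a_ib_i$ when $e$ is, or already was, deleted from $G$.

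If the other end of $e$ is already in $U$, with index $j$, we also connect $b_i$ to $b_j$. Choose a copy $c$ and a string $\mu$ uniformly at random, and take the two paths that climb from $b_i$ and $b_j$ through copy $c$ to $(c,g,\mu)$. Repeat until they avoid the nodes of all earlier connections. Then delete every edge incident to their nodes, including the ties, except for the edges of the two paths and the edges $a_ib_i$ and $a_jb_j$. Edges between unused nodes are never deleted, so the paths are present when they are needed.

At level $\ell$, the path from $b_i$ visits a uniformly random node among the $4(g+1)2^\ell$ nodes whose last $g-\ell$ bits agree with $i$. Only $2^\ell$ ports have these last bits, and each has at most one path. So at most $2^\ell$ of these nodes are in use. By a union bound over two paths and $g+1$ levels, an attempt succeeds with probability at least $1/2$.

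A source-sink cut of capacity less than $\theta$ cuts no edge of capacity $\theta$. So we may contract the remaining path edges, port-to-butterfly edges, butterfly edges, and ties. Each block becomes a vertex of $U$, and all tied nodes merge with $t$. The result is $G$ with $V\setminus U$ contracted into $t$, in which each edge $e$ inside $U$ is subdivided into two edges of capacity $w(e)$. Hence the minimum cut is less than $\theta$ exactly when the required set $X$ exists. We have used only deletions and capacity decreases, $\Otil(M)$ in total.
\end{proof}

\subsection{The Algorithm}

The \emph{probes} of an active vertex $v$ are the vertices outside $U_v^\circ$ that are adjacent to it in $H$. If $U_v=\emptyset$, the only probe is $v$ itself. A vertex is \emph{touched} if it lost an edge of $G$ since the previous call; at the first call, all vertices are touched.

\begin{algorithm}[H]
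\caption{$\Repair(x)$}\label{alg:repair}
\DontPrintSemicolon
$r\gets$ the leader of $K(x)$, and $Q\gets\{x,r\}$.\;
For $v\in Q\setminus\{r\}$ and a probe $z$ of $v$, the \emph{test} $(v,z)$ is the oracle query with $A=\{x,v,z\}$ and $B=\{u\in Q:\rho(u)<\rho(v)\}$. It fails if $A\cap B\neq\emptyset$.\;
\While{some test $(v,z)$ returns a cut $Y$}{
 $u\gets$ the leader of $Y$.\;
 \leIf{$u=v$}{$U_v\gets U_v\cup Y$}{$Q\gets Q\cup\{u\}$.}
}
\end{algorithm}

\begin{algorithm}[H]
\caption{$\Report()$}\label{alg:report}
\DontPrintSemicolon
\lForEach{touched vertex $x$}{$\Repair(x)$.}
$D\gets\emptyset$.\;
\ForEach{active vertex $v$ whose tester has fired}{
 Let $G_v$ be $G$ with $V\setminus U_v$ contracted to one vertex.\;
 $D\gets D\cup D_\theta(G_v)$, computed by Theorem~\ref{thm:gh}.\;
}
\Return $D$.\;
\end{algorithm}

\paragraph{Correctness.}
Contraction does not decrease connectivity, so we always have $D\subseteq D_\theta(G)$. The converse follows from the next lemma.

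\begin{lemma}\label{lem:cover}
After the repairs, every deficient cut $X$ that avoids the leader of its component satisfies $v\in X\subseteq U_v$ for some active vertex $v$.
\end{lemma}
\begin{proof}
The cut $X$ contains a touched vertex $x$. Otherwise, the same edges left $X$ at the previous call, so $X$ was deficient then. These edges, of which there is at least one, would have been deleted since.

Consider the end of $\Repair(x)$, when all tests have failed. Let $v$ be the leader of $Q\cap X$, a set that contains $x$. Then $v\ne r$, so $v$ is active, and $X$ avoids the set $B$ used in the tests of $v$. Since $d_H(X)\le1.1\lambda$, a test $(v,z)$ with $z\in X$ cannot fail. So no probe of $v$ lies in $X$. In particular $U_v\ne\emptyset$, and so $v\in U_v$. As $H[X]$ is connected and contains no probe, $X\subseteq U_v$. Later repairs only enlarge $U_v$.
\end{proof}

Let $e\in D_\theta(G)$. Then $e$ leaves a deficient cut $X$. Replacing $X$ by its complement within the component if necessary, we may assume that $X$ avoids the leader. For the vertex $v$ given by Lemma~\ref{lem:cover}, the tester has fired, and $X$ has the same value in $G_v$ as in $G$. Hence $e\in D_\theta(G_v)\subseteq D$.

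\paragraph{Running Time.}
$\Repair$ is called $O(m)$ times. Every vertex added to $Q$ leads a small cut containing $x$, so $|Q|=O(\log^2m)$ by Lemma~\ref{lem:rank}(b). Each $v$ has $O(\lambda)$ probes by Lemma~\ref{lem:volume}. So one iteration of the loop asks $\Otil(1)$ queries, each with $\Otil(1)$ terminals.

Every successful iteration makes progress. If $u=v$, then $U_v$ gains $z$. Otherwise $\rho(u)<\rho(v)$ and $u\notin B$, so $u$ is new to $Q$. By Lemma~\ref{lem:volume}, there are $\Otil(m)$ iterations in total, and the oracle takes $\Ohat(m)$ time.

To list the probes of $v$, we store the edges of $H$ that leave $U_v$. We discard an edge when we find that it was deleted, no longer leaves $U_v$, or lies outside $K(v)$. To add $Y$, we search $H-F$ from the probes that lie in $Y$, without entering $U_v$. This finds $Y\setminus U_v$, because $Y$ is a component of $H-F$ containing $v$. Each vertex also keeps a list of the regions that contain it, so that deletions can be passed to the testers. All of this work, including the testers themselves, takes $\Ohat(m+\sum_v\vol(U_v))=\Ohat(m)$ time.

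Finally, suppose that $\Report$ processes $v$, and let $X$ satisfy $v\in X\subseteq U_v$ and $d_G(X)<\theta$. All edges leaving $X$ are deleted before the next call. From then on $K(v)\subseteq U_v$, so $v$ is inactive. Thus each vertex is processed at most once, at cost $\Ohat(\vol(U_v))$. This completes the proof of Lemma~\ref{lem:monitor}.

\section{The Cut Oracle}\label{sec:oracle}

It remains to prove Lemma~\ref{lem:oracle}. Following \cite{EHL25,EHL26}, we repeatedly contract the graph while approximately preserving its small cuts. Set
\[ \phi=m^{-\eta},\qquad \epsilon=\eta/100,\qquad c=2\lambda. \]
One level of the hierarchy works as follows. It receives a multigraph $J$, initially empty, through \emph{batches} of edge insertions and deletions. Each batch comes with a set $T$ of $\Otil(1)$ terminals. Isolated vertices are not stored.

\begin{lemma}\label{lem:level}
Suppose that $J$ has at most $M$ edges after every batch, where $\phi^{-2}\le M=\Otil(m)$. For some $\Gamma=m^{o(1)}$, we can maintain a partition of $V(J)$ into connected \emph{parts}, and the graph $J'$ obtained by contracting them, such that:
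\begin{enumerate}
\item[(a)] After every batch, $J'$ has at most $\Gamma\phi M$ edges.
\item[(b)] Over $u=m^{O(1)}$ updates and terminals, $J'$ undergoes at most $\Gamma(u+\phi M)$ edge updates, and the total time is $\Ohat(u+M)$.
\item[(c)] W.h.p., after every batch that leaves $J$ piecewise $\lambda$-connected, the following holds. For every set $S$ with $d_J(S)\le c$, there is a union of parts $S'$ with $S'\cap T=S\cap T$ and $d_J(S')\le(1+\epsilon)d_J(S)$.
\end{enumerate}
The batches may be chosen adaptively.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Let $J_0=H$, and let $M_0=\Otil(m)$ bound its number of edges. Obtain $J_{i+1}$ from $J_i$ by Lemma~\ref{lem:level}, and set $M_{i+1}=\Gamma\phi M_i\le m^{-\eta/2}M_i$. Stop at the first $L$ with $M_L\le\phi^{-2}$. Then $L\le3/\eta$.

We buffer deletions until a query $(A,B)$ arrives. Then we go through the levels in order, giving each its pending updates as one batch, with the images of $A\cup B$ as terminals. If the images of $A$ and $B$ in $J_L$ intersect, we fail. Otherwise we compute a minimum cut between them in $J_L$, in $\Ohat(1)$ time, and return its edges if there are at most $1.2\lambda$ of them. These are edges of $H$ that separate $A$ from $B$.

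Every $J_i$ is piecewise $\lambda$-connected, being a contraction of $H$. By (c), a set of value at most $1.1\lambda$ that contains $A$ and avoids $B$ yields such a set in each $J_i$, of value at most $1.1\lambda(1+\epsilon)^L\le1.1e^{0.03}\lambda\le1.2\lambda\le c$. So in that case we do not fail. Since $L$ is constant, (b) shows that every level receives $m^{1+o(1)}$ updates and terminals. The total time is $\Ohat(m)$.
\end{proof}

We now prove Lemma~\ref{lem:level}. We work in \emph{phases}. A phase begins at the first batch, and at any batch that would take the number of updates and terminals in the current phase above $\phi M$. In that case we start afresh from the updated graph and then process the terminals of the batch. There are $O(1+u/(\phi M))$ phases, and each handles $O(\phi M)$ updates and terminals.

During a phase, we run Theorem~\ref{thm:expander} on the graph consisting of those edges from the start of the phase that have not been deleted. We keep a shrinking set $I$ of \emph{inner} edges, which initially consists of the edges inside clusters. An edge leaves $I$ when it is deleted, when its ends fall into different clusters, or in a split as described below. The parts are the connected components of $I$.

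Vertices collect \emph{stubs}, which are not removed during the phase. An edge puts one stub on each of its ends if it is not inner at the start, when it is inserted, and when it leaves $I$. Each terminal of a batch receives $2c+1$ stubs. So every non-inner edge of $J$ owns a stub at both ends. For a vertex set $U$, let $b(U)$ be its number of stubs, $\partial(U)$ the number of inner edges leaving it, and $\vol_I(U)$ its sum of inner degrees.

By expansion, there is a bound $q=m^{o(1)}/\phi$ such that a set $S$ with $d_J(S)\le c$ has, within each cluster, a side of degree sum at most $q$. Every part $P$ lies in one cluster, so
\begin{equation}\label{eq:local}
\min\{\vol_I(P\cap S),\vol_I(P\setminus S)\}\le q.
\end{equation}
Call a nonempty proper subset $U$ of a part $P$ \emph{sparse} if
\[ \vol_I(U)\le q,\qquad\partial(U)\le c,\qquad\min\{b(U),b(P\setminus U)\}>(1+\epsilon)\partial(U). \]
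To \emph{split} $U$ is to remove from $I$ the inner edges that leave $U$. At the end of each batch, we split sparse sets for as long as the following search finds any.

\paragraph{Finding Sparse Sets.}
Call $U$ \emph{robust} if it is connected by inner edges and every nonempty proper subset $W$ of $U$ has $\partial(W)\ge\lambda/3$.

\begin{lemma}\label{lem:robust}
If $J$ is piecewise $\lambda$-connected, then every inclusion-minimal sparse set is robust.
\end{lemma}
\begin{proof}
Let $U\subset P$ be a minimal sparse set. Suppose that $\emptyset\ne W\subsetneq U$ and $\partial(W)<\lambda/3$. Both $W$ and $P\setminus W$ are cuts of $J$, so each has more than $2\lambda/3$ stubs. Then $W$ is sparse, a contradiction. Suppose next that $U$ is disconnected. Both $b$ and $\partial$ are additive over its components, so some component $W$ has $b(W)>(1+\epsilon)\partial(W)$. Also $b(P\setminus W)\ge b(P\setminus U)>(1+\epsilon)\partial(W)$. So $W$ is again sparse.
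\end{proof}

A \emph{search from $x$} gives the inner edges independent uniform labels as they are encountered. It runs Prim's algorithm from $x$ for as long as $\vol_I$ of the visited set is at most $q$, and it tests each visited set for sparseness. This takes $\Otil(q)$ time.

\begin{lemma}\label{lem:search}
If $x$ lies in a robust sparse set $U$, then a search from $x$ finds a sparse set with probability at least $(c+1)^{-5}(q+6)^{-12}=m^{-O(\eta)}$.
\end{lemma}
\begin{proof}
Contract the inner edges incident to $U$ in increasing order of label. If $U$ becomes a single vertex before an edge leaving $U$ is reached, then Prim's algorithm visits exactly $U$ at some point. When $U$ consists of $j\ge2$ supervertices, each has $\partial\ge c/6$. So at least $\max\{1,(j-6)c/12\}$ edges join different supervertices of $U$, while at most $c$ edges leave $U$. The next contraction therefore stays inside $U$ with probability at least $\max\{\frac1{c+1},\frac{j-6}{j+6}\}$. Multiplying over $j=2,\dots,|U|$, where $|U|\le q$, gives the bound.
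\end{proof}

We keep \emph{marks} on vertices, with the invariant that every robust sparse set contains a marked vertex. At the start of a phase, we mark every vertex that has a stub. All later changes consist of steps that either add one stub, or remove one inner edge and add its two stubs. After each step, we mark the one or two affected vertices. In each part that contains an affected vertex, we also mark the vertices holding $2c+3$ arbitrary stubs, or all stubs if there are fewer.

To check the invariant, let $U\subset P$ be robust and sparse after a step, and suppose that it contains no affected vertex. Its stubs and incident inner edges have not changed. If it was sparse before, then it already contains a mark. Otherwise, the rest of its old part had at most $(1+\epsilon)\partial(U)\le2c$ stubs, and $P$ contains an affected vertex. Now $b(P\setminus U)\le2c+2$ and $b(U)\ge1$, so one of the chosen stubs lies in $U$.

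At the end of a batch, while some vertex $x$ is marked, we run $\Ohat(1)$ searches from $x$ with fresh labels. If one finds a sparse set, we split it. Otherwise we unmark $x$, which preserves the invariant w.h.p.\ by Lemma~\ref{lem:search}.

\paragraph{Correctness.}
Suppose that $J$ is piecewise $\lambda$-connected when no marks remain. By the invariant and Lemma~\ref{lem:robust}, there is no sparse set. Let $d_J(S)\le c$, let $P$ be a part with vertices both in and outside $S$, and put $x_P=\partial(P\cap S)\le c$. By \eqref{eq:local}, and since neither $P\cap S$ nor $P\setminus S$ is sparse, one of these two sets has at most $(1+\epsilon)x_P\le2c$ stubs. That set contains no terminal. Move it to the other side of $S$, for all such parts at once, and call the result $S'$. No inner edge leaves $S'$, and every non-inner edge that newly crosses owns a stub in a moved set. Hence
\[ d_J(S')\le d_J(S)-\sum_Px_P+(1+\epsilon)\sum_Px_P\le(1+\epsilon)d_J(S). \]
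This proves (c).

\paragraph{Running Time.}
We first bound the number of stubs.

\begin{lemma}\label{lem:stubs}
A phase creates at most $\phi M\cdot m^{o(1)}$ stubs.
\end{lemma}
\begin{proof}
The bound holds for the stubs that do not come from splits, by Theorem~\ref{thm:expander} and the length of a phase. Let $a=\lceil3/\epsilon\rceil+1$. Define $f(y)=y^a$ on $[0,3c]$, and continue $f$ along its tangent for $y>3c$. Then $f$ is convex and superadditive, with slope at most $a(3c)^{a-1}=\Otil(1)$. Consider the potential $\sum_Pf(b(P))$. A new stub raises it by $\Otil(1)$, and it does not rise when a part falls into pieces.

Now consider a split of $x$ edges, where $1\le x\le c$. Let $b_1\le b_2$ be the numbers of stubs on the two sides before the split, and put $y=b_1+x>(2+\epsilon)x$. By convexity, the potential drops by at least
\[ f(b_1+b_2)-f(b_2+x)-f(b_1+x)\ge(y-2x)f'(y)-f(y). \]
The right side is constant in $y$ for $y\ge3c$. With $z=\min\{y,3c\}\ge(2+\epsilon)x$, it equals
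\[ z^{a-1}\bigl((a-1)z-2ax\bigr)\ge\bigl((a-1)\epsilon-2\bigr)x\ge x. \]
So a split that creates $2x$ stubs lowers the potential by at least $x$, even after counting these stubs. Splits therefore multiply the number of stubs by at most $\Otil(1)$.
\end{proof}

Every edge of $J'$ owns stubs, so (a) follows. We keep the parts in a dynamic connectivity structure. When a part falls into two, the piece with more stubs keeps its name in $J'$. We reattach the edges that own stubs in the other piece, each by a deletion and an insertion. The potential $\sum_Pb(P)\log b(P)$ shows that this causes $O(\log m)$ amortized updates per stub. Including the replacement of $J'$ at its start, a phase thus makes $\phi M\cdot m^{o(1)}$ updates to $J'$.

Each stub causes $O(c)$ marks and at most one split, and each mark or split accounts for $\Ohat(1)$ searches. The expander decomposition takes $\Ohat(M)$ time. So a phase takes $\Ohat(M)=\Ohat(\phi M)$ time. Summing over the phases gives (b), and completes the proof of Lemma~\ref{lem:level}.

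\appendix

\section{Computing Edge Strengths}\label{sec:strength}

We prove Corollary~\ref{cor:strength} by a simultaneous binary search. Suppose that all strengths lie in the integer interval $[a,b]$; initially $a=1$ and $b$ is the total weight. If $a=b$, we are done. Otherwise, let $k=\lceil(a+b)/2\rceil$ and compute the maximal $k$-edge-connected subgraphs $V_1,\dots,V_z$.

An edge inside some $V_i$ has strength at least $k$. Its strength is the same in $G[V_i]$, because every $k$-edge-connected subgraph lies within one part. We recurse on the union of the graphs $G[V_i]$ with the interval $[k,b]$.

An edge $e$ between different parts has strength $s<k$. Contracting the parts does not lower its strength. It does not raise it either: a $j$-edge-connected subgraph of the contracted graph that contains $e$ expands to a $\min\{j,k\}$-edge-connected subgraph of $G$, and so $j\le s$. We recurse on the contracted graph with the interval $[a,k-1]$.

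We discard isolated vertices and empty instances, and pad small instances as in Section~\ref{sec:prelim}. The recursion has depth $O(\log m)$, and the instances at each depth have at most $m$ edges in total before padding. By Theorem~\ref{thm:main}, the expected time is $\Ohat(m)$.

\end{document}
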